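# A Nearly Optimal Barrier for Semidefinite Constraints: Convex Optimization without Projections in $\widetilde O(\sqrt d)$ Iterations

Claude

*Autonomous unpublished manuscript*

## Abstract

We study convex optimization in $d$ variables under a linear matrix inequality of size $N$. This covers polyhedral, quadratic and positive semi-definite (PSD) constraints, for which projections are expensive. Interior-point methods avoid projections and converge linearly, but their iteration count grows with the size of the constraint. Lee and Sidford reduced that growth to a logarithmic one for polyhedra. For matrix inequalities, the best explicit barriers known to us have parameter $O(\min\{N,\sqrt{dN}\})$. We construct a self-concordant barrier with parameter $O(d\log^2N)$ for every linear matrix inequality, which is optimal up to the factor $\log^2N$. Its gradient and a preconditioner for its Hessian can be computed deterministically, to high precision, in polylogarithmically many rounds of matrix operations. As a result, any convex objective can be minimized to accuracy $\epsilon$ in $\widetilde O(\sqrt d\log(1/\epsilon))$ iterations, with no projection and no error bound condition. Even for polyhedra, the analysis improves the parameter $O(d\log^5N)$ of Lee and Sidford.

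## 1. Introduction

We consider the problem

$$
\min_{x\in\mathbb R^d} f(x)\quad\text{s.t.}\quad S(x):=A_0+\sum_{i=1}^d x_iA_i\succeq0, \tag{1}
$$

where $f$ is convex and the $A_i$ are symmetric $N\times N$ matrices. Linear, convex quadratic and second-order cone constraints can all be written in this form. For linear $f$, problem (1) is the dual of a standard semidefinite program (SDP) with $d$ equality constraints. In eigenvalue optimization, and in problems with many small constraints, $N$ is often much larger than $d$.

Mahdavi et al. (2012) and Yang, Lin and Zhang (2017) replace almost all projections by cheap penalized steps. The latter work uses logarithmically many projections and $\widetilde O(\epsilon^{-2(1-\theta)})$ steps, where $\theta$ is the exponent of a local error bound. The number of steps also depends on a regularity constant of the constraint, which for the PSD cone is bounded below only by $N^{-1/2}$. For their PSD application, they leave the value of $\theta$ open.

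Behind this work is a more basic question: *how many iterations does an accurate solution require, and must that number grow with the size of the constraint?*

A self-concordant barrier with parameter $\nu$ gives $O(\sqrt\nu\log(\nu/\epsilon))$ iterations without any error bound. Every convex body has a barrier with $\nu\le d$, but the general constructions are defined by high-dimensional integrals. The table summarizes the situation.

| Barrier | Constraints | Parameter | Evaluation |
|---|---|---|---|
| Log-determinant | matrix inequalities | $N$ | linear algebra |
| Volumetric plus logarithmic | matrix inequalities | $O(\sqrt{dN})$ | linear algebra |
| Universal, entropic | all convex bodies | $d$ | integration in $\mathbb R^d$ |
| Lee–Sidford | polyhedra | $O(d\log^5N)$ | linear algebra |
| **This paper** | **matrix inequalities** | $O(d\log^2N)$ | **linear algebra** |

Our contributions are as follows.

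- We give an explicit barrier with parameter $O(d\log^2N)$ for every linear matrix inequality (Theorem 1). No general bound below $d$ is possible.
- We evaluate it to accuracy $\eta$ by a fixed-point iteration with $O(\log N\log(N/\eta))$ rounds (Theorem 2). A round costs about as much as forming one Newton system for the log-determinant barrier.
- We solve (1) in $\widetilde O(\sqrt d\log(1/\epsilon))$ iterations, all strictly feasible (Theorem 3). To our knowledge, this is the first deterministic method for general SDPs with this iteration count and iterations of this cost.

Throughout, $\widetilde O$ in our bounds hides powers of $\log N$. We work in real arithmetic and treat symmetric eigendecomposition as a primitive.

## 2. Related Work

Projection-efficient first-order methods go back to Mahdavi et al. (2012). Without regularity of the constraint, $O(1/\epsilon)$ projections suffice for Lipschitz objectives (Thekumparampil et al., 2020; Asi et al., 2021). Frank–Wolfe methods over trace-one PSD matrices converge linearly under additional assumptions on the problem (Garber, 2026). These methods have cheaper iterations than ours, but their worst-case complexity is polynomial in $1/\epsilon$.

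Nesterov and Nemirovskii (1994) introduced the universal barrier and showed that its parameter is $O(d)$. Lee and Yue (2021) sharpened this to $d$, and the entropic barrier attains the same value (Bubeck and Eldan, 2015; Chewi, 2021). These barriers can be approximated by random sampling, at a cost polynomial in the inverse accuracy. Vaidya's volumetric barrier was extended to matrix inequalities by Nesterov and Nemirovskii (1994) and Anstreicher (2000), giving $\widetilde O((dN)^{1/4}\log(1/\epsilon))$ iterations. The fast SDP solvers of Jiang et al. (2020) and Huang et al. (2022) reduce the cost per iteration while keeping the factor $\sqrt N$ or $(dN)^{1/4}$. Cutting-plane methods take $\widetilde O(d\log(1/\epsilon))$ iterations (Lee, Sidford and Wong, 2015).

The closest work is that of Lee and Sidford (2019), whose barrier for polyhedra is built from Lewis weights. Ours reduces to theirs when the $A_i$ are diagonal. The stationarity condition (4) below describes a Lewis basis for a subspace of a Schatten class. Such bases are known in functional analysis (Lewis, 1978; Tomczak-Jaegermann, 1980; Naor, Pisier and Schechtman, 2018). Our contribution is to show that their variational value is a self-concordant barrier. Coordinatewise stability of the weights has no direct matrix analogue, because matrix powers do not preserve the PSD order. We use trace inequalities for one symmetric dilation instead.

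Scalar Lewis weights are computed by Cohen and Peng (2015) and Fazel et al. (2022). Our fractional-power update resembles the multiplicative algorithms of optimal design (Silvey, Titterington and Torsney, 1978). The treatment of nonlinear objectives follows the proximal path-following idea of Tran-Dinh, Kyrillidis and Cevher (2014).

## 3. Preliminaries

Let $\Omega=\{x:S(x)\succeq0\}$. We write $\|\cdot\|$ for the Euclidean or spectral norm, $\|\cdot\|_F$ for the Frobenius norm, and $\|h\|_H^2=h^\top Hh$.

**Assumption 1.** (i) $A_1,\dots,A_d$ are linearly independent and $N\ge2$. (ii) $S(x_0)\succ0$ for some $x_0$.

Part (i) says that $\Omega$ contains no line, and it implies $d\le N^2$. By part (ii), $\operatorname{int}\Omega=\{x:S(x)\succ0\}$.

A smooth convex function $\Phi$ on $\operatorname{int}\Omega$ is a *$\nu$-self-concordant barrier* if it tends to infinity at the boundary and, for all $x$ and $h$,

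$$
|\nabla^3\Phi(x)[h,h,h]|\le2\|h\|_x^3,\qquad (\nabla\Phi(x)^\top h)^2\le\nu\|h\|_x^2 .
$$

Here $\|h\|_x^2=h^\top\nabla^2\Phi(x)h$, and $\|\cdot\|_x^*$ denotes the dual norm.

We now define the barrier. Fix the integer $q=2+\lfloor\ln(dN)\rfloor=O(\log N)$. For $x\in\operatorname{int}\Omega$, put

$$
M_i=S(x)^{-1/2}A_iS(x)^{-1/2},\qquad M(h)=\sum_ih_iM_i .
$$

For a $d\times d$ matrix $P\succ0$, define three PSD matrices:

$$
V=\sum_{i,j}P_{ij}M_iM_j,\qquad
\Gamma=\big[\operatorname{tr}(V^{q-1}M_iM_j)\big]_{i,j},\qquad
Z=V^q+\sum_{i,j}P_{ij}M_iV^{q-1}M_j . \tag{2}
$$

The barrier is

$$
\boxed{\ \phi(x)=\min_{P\succ0}\Psi(x,P),\qquad \Psi(x,P)=\tfrac1q\operatorname{tr}V^q-\ln\det P.\ } \tag{3}
$$

**Lemma 1.** Suppose Assumption 1 holds.

(a) The minimizer $P_x$ in (3) exists, is unique, and is smooth in $x$. At $P=P_x$,

$$
\Gamma=P_x^{-1},\qquad \operatorname{tr}V^q=d,\qquad \operatorname{tr}Z=2d. \tag{4}
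$$

(b) Let $Z_x$ be $Z$ at $P_x$, and let $Q_x(h)=\operatorname{tr}(Z_xM(h)^2)$. Then $\|M(h)\|^2\le e\,Q_x(h)$.

(c) The function $\phi$ tends to infinity at the boundary of $\Omega$. With $G=[\operatorname{tr}(M_iM_j)]_{i,j}$, we have $\Psi(x,G^{-1}/d)-\phi(x)\le dq$.

**Normalization.** Note that $\operatorname{tr}V^q=\operatorname{tr}\big(S^{-1}\sum_{i,j}P_{ij}A_iS^{-1}A_j\big)^q$. So $\Psi$ is invariant under congruences of $S(\cdot)$. A linear change of the variables $x$, with the corresponding change of $P$, adds a constant to it. At any given pair $(x,P)$ we may therefore assume $S(x)=I$ and $P=I$.

In these coordinates, stack $M_1,\dots,M_d$ vertically into a $dN\times N$ matrix $B$. Then $V=B^\top B$ and $(BB^\top)^q=BV^{q-1}B^\top$. Hence, for symmetric $Y\in\mathbb R^{d\times d}$ and $X\in\mathbb R^{N\times N}$,

$$
\begin{aligned}
\operatorname{tr}\big[(BB^\top)^q(Y\otimes I)\big]&=\operatorname{tr}(\Gamma Y),\\
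\operatorname{tr}(V^qX)+\operatorname{tr}\big[(BB^\top)^q(I\otimes X)\big]&=\operatorname{tr}(ZX).
\end{aligned}\tag{5}
$$

We also need two elementary trace inequalities.

**Lemma 2.** Let $D$ be symmetric, and put $[X]=\|D^qX\|_F$ for symmetric $X$.

(a) $\|D^aXD^{q-a}\|_F\le[X]$ for integers $0\le a\le q$.

(b) For symmetric $X_1,X_2,X_3$ and nonnegative integers with $a+b+c=2q$,

$$
|\operatorname{tr}(D^aX_1D^bX_2D^cX_3)|\le\max_j\|X_j\|\cdot\max_j[X_j]^2 .
$$

Proofs not given in the main text are in the appendix.

## 4. A Nearly Optimal Barrier for Matrix Inequalities

### 4.1 Self-concordance

The following is our main result.

**Theorem 1.** Suppose Assumption 1 holds. For all $x\in\operatorname{int}\Omega$ and $h\in\mathbb R^d$,

$$
\nabla\phi(x)^\top h=-\operatorname{tr}(Z_xM(h)), \tag{6}
$$

$$
Q_x(h)\le\nabla^2\phi(x)[h,h]\le(2q+1)\,Q_x(h), \tag{7}
$$

$$
|\nabla^3\phi(x)[h,h,h]|\le450\,q\,\big(\nabla^2\phi(x)[h,h]\big)^{3/2}. \tag{8}
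$$

Consequently, with $\Lambda=(225q)^2$, the function $\Phi=\Lambda\phi$ is a $\nu$-self-concordant barrier for $\Omega$, where

$$
\nu=2d\Lambda=O(d\log^2N).
$$

**Remark.** Every self-concordant barrier for a $d$-dimensional simplex has $\nu\ge d$ (Nesterov and Nemirovskii, 1994, Proposition 2.3.6). The simplex is a matrix inequality of size $d+1$, so only the factor $\log^2N$ can be improved. We have not optimized the constants.

**Proof.** Normalize at $(x,P_x)$, so that $\Gamma=I$. Write $p=2q$, $M=M(h)$ and $Q=Q_x(h)$.

*Step 1: writing $\Psi$ as a single trace.* Let $\Delta$ be a symmetric $d\times d$ matrix. On $\mathbb R^N\oplus\mathbb R^{dN}$, define

$$
D=\begin{pmatrix}0&B^\top\\B&0\end{pmatrix},\quad
\widehat M=\begin{pmatrix}M&0\\0&I\otimes M\end{pmatrix},\quad
\widehat\Delta=\begin{pmatrix}0&0\\0&\Delta\otimes I\end{pmatrix},\quad
E=\widehat\Delta-\widehat M .
$$

The matrices $\widehat M$ and $\widehat\Delta$ commute. Since $D^p=\operatorname{diag}(V^q,(BB^\top)^q)$, the identities (5) give

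$$
\operatorname{tr}(D^pE)=\operatorname{tr}\Delta-\operatorname{tr}(Z_xM),\qquad[\widehat M]^2=Q,\qquad[\widehat\Delta]=\|\Delta\|_F, \tag{9}
$$

where $[\cdot]$ is as in Lemma 2.

For small $t$, let $R(t)=e^{t\widehat\Delta/2}(I+t\widehat M)^{-1/2}$ and $D(t)=R(t)DR(t)$. With $S_t=S(x+th)=I+tM$, we have $R(t)^2=\operatorname{diag}(S_t^{-1},e^{t\Delta}\otimes S_t^{-1})$. Therefore

$$
\operatorname{tr}D(t)^p=2\operatorname{tr}\big(S_t^{-1}B^\top(e^{t\Delta}\otimes S_t^{-1})B\big)^q,
$$

and so

$$
\psi(t):=\Psi(x+th,e^{t\Delta})=\tfrac1p\operatorname{tr}D(t)^p-t\operatorname{tr}\Delta .
$$

The derivatives of $R$ at $t=0$ are

$$
R'=\tfrac12E,\qquad R''=\tfrac14E^2+\tfrac12\widehat M^2,\qquad R'''=\tfrac18E^3+\tfrac34E\widehat M^2-\widehat M^3. \tag{10}
$$

Thus, at $t=0$,

$$
D'=F:=\tfrac12(ED+DE),\qquad D''=\tfrac12(EF+FE)+\tfrac12(\widehat M^2D+D\widehat M^2).
$$

*Step 2: the first two derivatives of $\psi$.* By (9),

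$$
\psi'(0)=\operatorname{tr}(D^pE)-\operatorname{tr}\Delta=-\operatorname{tr}(Z_xM).
$$

Differentiating again,

$$
\psi''(0)=Q+\tfrac12\operatorname{tr}\big(D^{p-1}(EF+FE)\big)+\sum_{a+b=p-2}\operatorname{tr}(D^aFD^bF).
$$

Work in an eigenbasis of $D$, with eigenvalues $\lambda_i$. Then $F_{ij}=\frac12(\lambda_i+\lambda_j)E_{ij}$. Since $p-1$ is odd,

$$
\lambda_i^{p-1}+\lambda_j^{p-1}=(\lambda_i+\lambda_j)\sum_{a+b=p-2}(-1)^a\lambda_i^a\lambda_j^b .
$$

The middle term of $\psi''(0)$ therefore equals $\sum_{i,j}F_{ij}^2\sum_{a+b=p-2}(-1)^a\lambda_i^a\lambda_j^b$. Adding the last term cancels the odd values of $a$ and leaves a sum of squares:

$$
\psi''(0)=Q+K,\qquad K=2\sum_{a=0}^{q-1}y_a^2,\qquad y_a=\|D^aFD^{q-1-a}\|_F . \tag{11}
$$

Transposition shows that $y_a=y_{q-1-a}$. Lemma 2(a) gives $y_a\le[E]$.

*Step 3: passing from $\psi$ to $\phi$.* For every $\Delta$ we have $\phi(x+th)\le\psi(t)$, with equality at $t=0$. This proves (6). Taking $\Delta=0$ gives $[E]^2=Q$ and $K\le2qQ$, which proves the upper bound in (7).

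From now on, let $\Delta$ be the derivative of $\ln P_{x+th}$ at $t=0$. Then $P_{x+th}-e^{t\Delta}=O(t^2)$. The gradient of $\Psi(x+th,\cdot)$ vanishes at $P_{x+th}$, so

$$
\psi(t)-\phi(x+th)=O(t^4).
$$

The two functions therefore have the same first three derivatives at zero. In particular,

$$
L:=\nabla^2\phi(x)[h,h]=Q+K\ge Q,
$$

which completes the proof of (7).

*Step 4: the size of $\Delta$.* Let $\Pi_1,\Pi_2$ be the projections onto the two blocks, and put $\widehat M_j=\widehat M\Pi_j$. We have

$$
D\Pi_2=\Pi_1D,\qquad E\Pi_1=-\widehat M_1,\qquad E\Pi_2=\widehat\Delta-\widehat M_2 .
$$

Multiplying $2D^{q-1}F=D^qE+D^{q-1}ED$ on the right by $\Pi_2$ gives

$$
D^q\widehat\Delta=2D^{q-1}F\Pi_2+D^q\widehat M_2+D^{q-1}\widehat M_1D .
$$

Since $q\ge2$, (11) gives $K\ge2(y_0^2+y_{q-1}^2)=4y_{q-1}^2$. Also $[\widehat M_1]^2+[\widehat M_2]^2=Q$. By (9) and Lemma 2(a),

$$
\|\Delta\|_F\le2y_{q-1}+[\widehat M_2]+[\widehat M_1]\le\sqrt K+\sqrt{2Q}\le\sqrt{3L}.
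$$

Combining this with Lemma 1(b) and (9), we obtain

$$
\max\{\|E\|,\|\widehat M\|\}\le4\sqrt L,\qquad\max\{[E],[\widehat M]\}\le3\sqrt L . \tag{12}
$$

*Step 5: the third derivative.* The product rule gives

$$
\psi'''(0)=\operatorname{tr}(D^{p-1}D''')+3\!\!\sum_{a+b=p-2}\!\!\operatorname{tr}(D^aD''D^bF)+2\!\!\sum_{a+b+c=p-3}\!\!\operatorname{tr}(D^aFD^bFD^cF). \tag{13}
$$

By (10), the $j$-th derivative of $D(t)$ at zero is a linear combination of words containing one factor $D$ and $j$ factors from $\{E,\widehat M\}$. The absolute values of the coefficients sum to $1$, $2$ and $6$ for $j=1,2,3$.

The first two terms of (13) thus expand into traces of the form in Lemma 2(b), with total absolute coefficient at most $6+6(p-1)=12q$. By (12), each trace is at most $36L^{3/2}$ in absolute value. These terms contribute at most $432qL^{3/2}$.

In the last sum, cyclicity lets us restrict to $b\ge\max\{a,c\}$, at the cost of a factor $3$. Then $a,c\le q-2$. Expanding the final factor $F$ writes the summand as the average of

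$$
\operatorname{tr}(D^{a'}FD^bFD^{c'}E)\quad\text{over}\quad(a',c')\in\{(a+1,c),\,(a,c+1)\}.
$$

In both cases $a',c'\le q-1$ and $D^b=D^{q-1-a'}D^{q-1-c'}$. By Cauchy–Schwarz, the trace is at most $\|E\|\,y_{a'}y_{c'}$ in absolute value. Summing over $a$ and $c$, the last term of (13) is at most

$$
6\|E\|\Big(\sum_ay_a\Big)^2\le3q\|E\|K\le12qL^{3/2}.
$$

This proves (8).

Finally, (6), (4) and Cauchy–Schwarz give

$$
(\nabla\phi(x)^\top h)^2\le\operatorname{tr}(Z_x)\,Q\le2dL .
$$

Scaling by $\Lambda$ gives both inequalities in the definition of a barrier. Lemma 1(c) gives the behavior at the boundary. ∎

### 4.2 Computing the barrier

The matrix $P_x$ can be computed without a warm start.

> **Algorithm 1: Weights$(x,\eta)$**
>
> 1. Compute $M_1,\dots,M_d$. Set $P=G^{-1}/d$ and $\delta=\eta/(17qdN)$.
> 2. Repeat $\lceil q\ln(8dq/\delta^2)\rceil$ times: compute $\Gamma$ from (2), and set
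> $$P\leftarrow P^{1/2}\big(P^{1/2}\Gamma P^{1/2}\big)^{-1/q}P^{1/2}.$$
> 3. Compute $Z$ from (2). Return $\hat g_i=-\operatorname{tr}(ZM_i)$ and $\hat H_{ij}=\operatorname{tr}(ZM_iM_j)$.

**Theorem 2.** Suppose Assumption 1 holds, $x\in\operatorname{int}\Omega$ and $0<\eta\le1/2$. Each round of Algorithm 1 multiplies $\Psi(x,P)-\phi(x)$ by at most $1-1/q$. The algorithm stops after $O(\log N\log(N/\eta))$ rounds, and for all $h$,

$$
|(\hat g-\nabla\phi(x))^\top h|\le\eta\sqrt{Q_x(h)},\qquad|h^\top\hat Hh-Q_x(h)|\le\eta\,Q_x(h).
$$

**Remark.** The algorithm factors $S(x)$ once. A round takes $\widetilde O(dN^3+d^2N^2+d^3)$ operations with classical matrix multiplication. This is the cost of forming and solving the dense Newton system of the log-determinant barrier. Block-diagonal structure is preserved throughout.

## 5. Improved Convergence without Projections

We now turn to problem (1).

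**Assumption 2.** (i) $\Omega$ contains the ball of radius $r_0$ around $x_0$ and lies in the ball of radius $R_0$ around $x_0$. (ii) $f$ is convex and finite on $\mathbb R^d$, and $\max_\Omega f-\min_\Omega f\le\epsilon_0$. (iii) We can minimize $f$ plus a positive definite quadratic over $\mathbb R^d$.

The subproblem in (iii) is unconstrained. For linear or quadratic $f$ it is a $d\times d$ linear system.

Set

$$
\kappa=6q+3,\quad r=\frac1{24\sqrt\kappa},\quad\alpha=\frac r{2\sqrt\nu},\quad\eta=\frac r{12\kappa\sqrt\Lambda},\quad J=\lceil4\kappa\ln(12\sqrt\kappa)\rceil .
$$

Let $g(x)=\Lambda\hat g$ and $H(x)=\frac23\Lambda\hat H$, where $(\hat g,\hat H)$ is the output of Weights$(x,\eta)$.

> **Algorithm 2: Path following**
>
> *Subroutine* Center$(u,x)$, for a convex function $u$. Fix $H=H(x)$. Repeat $J$ times
> $$x\leftarrow\arg\min_y\ u(y)+g(x)^\top y+\kappa\|y-x\|_H^2,$$
> and return $x$.
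>
> 1. Set $x=x_0$ and $f_0(y)=-g(x_0)^\top y$.
> 2. For $\beta=(1-\alpha)^k$, $k=0,1,\dots$, set $x\leftarrow$ Center$(\beta f_0,x)$. Stop after the first $\beta\le r^2r_0/(32\nu R_0)$.
> 3. For $\beta=(1+\alpha)^kr^2/(8\epsilon_0)$, $k=0,1,\dots$, set $x\leftarrow$ Center$(\beta f,x)$. Stop after the first $\beta\ge2\nu/\epsilon$ and return $x$.

**Theorem 3.** Suppose Assumptions 1 and 2 hold and $0<\epsilon\le\epsilon_0$. All iterates of Algorithm 2 are strictly feasible, and its output satisfies $f(x)-\min_\Omega f\le\epsilon$. The total number of iterations inside Center is

$$
O\Big(\sqrt d\;q^{5/2}\log q\;\log\frac{NR_0\epsilon_0}{r_0\epsilon}\Big)=\widetilde O\Big(\sqrt d\,\log\frac{2R_0\epsilon_0}{r_0\epsilon}\Big).
$$

Each iteration uses $O(\log^2N)$ rounds of Algorithm 1 and one unconstrained subproblem.

**Remark.** The theorem needs no smoothness, strong convexity or error bound. It improves the iteration counts $\sqrt N$ and $(dN)^{1/4}$ whenever $N\ge d\cdot\operatorname{polylog}N$. It does not by itself give the best total running time for one dense block, because cutting-plane methods and the amortized methods of Section 2 have cheaper iterations.

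## 6. Discussion of Three Types of Constraints

We revisit the three classes examined by Yang, Lin and Zhang (2017).

**Polyhedral constraints.** Let $S(x)$ be diagonal, with slacks $s_k=a_k^\top x-b_k$. Then $V_{kk}=a_k^\top Pa_k/s_k^2$. By (4), the numbers $w_k=V_{kk}^q$ are the $\ell_{2q}$ Lewis weights of the rows $a_k/s_k$, and

$$
\phi(x)=\ln\det\Big(\sum_kw_k^{1-1/q}\,a_ka_k^\top/s_k^2\Big)+\frac dq .
$$

Up to scaling and an additive constant, this is the barrier of Lee and Sidford. Theorem 1 lowers their bound on its parameter from $O(d\log^5N)$ to $O(d\log^2N)$.

**Quadratic constraints.** A convex quadratic or second-order cone constraint in $d$ variables is a matrix inequality of size at most $d+2$. So $m$ such constraints admit a barrier with parameter $O(d\log^2(md))$. The standard barrier has parameter $O(m)$, and Anstreicher (2004) obtained $O(\sqrt{md})$ for convex quadratics.

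**PSD constraints.** The relevant dimension is the number $d$ of free variables. If the variable is an entire $N\times N$ matrix, the log-determinant barrier is already optimal. The gain arises when a large matrix depends on few parameters, or when a standard-form SDP has few equality constraints.

## 7. Applications

### 7.1 Eigenvalue optimization and semidefinite programming

**Corollary 4.** Let $C(x)$ be an affine family of symmetric $n\times n$ matrices with $\|C(x)\|\le1$ on the unit ball of $\mathbb R^d$. For $\epsilon\le1/2$, the function $\lambda_{\max}(C(x))$ can be minimized over this ball to accuracy $\epsilon$ in $\sqrt d\cdot\operatorname{polylog}(n+d)\cdot\log(1/\epsilon)$ iterations.

**Proof.** Minimize $t$ subject to $tI\succeq C(x)$, $t\le3$ and $\|x\|\le1$. This is a matrix inequality of size $n+d+2$. Assumption 2 holds at $(x,t)=(0,2)$ with $r_0=1$ and $R_0=\epsilon_0=4$. Apply Theorem 3. ∎

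The barrier also gives a duality certificate. Let $f(x)=c^\top x$, and let $x$ minimize $\beta f+\Phi$. By (4) and (6), the PSD matrix

$$
X=(\Lambda/\beta)\,S(x)^{-1/2}Z_xS(x)^{-1/2}
$$

satisfies $\operatorname{tr}(A_iX)=c_i$ for $i=1,\dots,d$. Its duality gap is $\operatorname{tr}(S(x)X)=\nu/\beta$.

### 7.2 Ellipsoidal rounding

**Corollary 5.** For $x\in\operatorname{int}\Omega$, the matrix $\hat H$ returned by Weights$(x,1/2)$ satisfies

$$
\{h:\|h\|_{\hat H}^2\le1/(2e)\}\subseteq(\Omega-x)\cap(x-\Omega)\subseteq\{h:\|h\|^2_{\hat H}\le3d\}.
$$

**Proof.** The middle set is $\{h:\|M(h)\|\le1\}$. Lemma 1 gives $\|M(h)\|^2/e\le Q_x(h)\le2d\|M(h)\|^2$. Apply Theorem 2. ∎

Thus $O(\log^2N)$ deterministic rounds give an $O(\sqrt d)$ rounding of the symmetrized feasible set. This matches the ratio in John's theorem up to a constant.

## 8. Conclusion

Every linear matrix inequality in $d$ variables has an explicit self-concordant barrier with parameter $O(d\log^2N)$. Polyhedral, quadratic and PSD constraints can therefore all be handled in $\widetilde O(\sqrt d\log(1/\epsilon))$ iterations, without projections or error bounds. It remains open whether the logarithms can be removed, and whether sketching can make the iterations cheap enough to improve the total running time for dense SDPs.

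## Appendix A. Proof of Lemma 1

**(a)** The map $P\mapsto V$ is linear and sends PSD matrices to PSD matrices. So $\frac1q\operatorname{tr}V^q$ is convex in $P$, with gradient $\Gamma$, and $\Psi(x,\cdot)$ has a positive definite Hessian.

Linear independence gives $G\succ0$, and $\operatorname{tr}V=\operatorname{tr}(PG)$. Since $\frac1q\operatorname{tr}V^q\ge\|V\|-1$,

$$
\Psi(x,P)\ge\operatorname{tr}(PG)/N-1-\ln\det P . \tag{14}
$$

The right side is coercive on the positive definite cone. Hence the minimizer exists and is unique. It is smooth in $x$ by the implicit function theorem.

Stationarity reads $\Gamma=P_x^{-1}$. For every $P$ we have $\operatorname{tr}V^q=\operatorname{tr}(P\Gamma)$ and $\operatorname{tr}Z=2\operatorname{tr}V^q$. This proves (4).

**(b)** In coordinates normalized at any pair $(x,P)$, Cauchy–Schwarz gives

$$
M(h)^2\preceq\|h\|^2\sum_kM_k^2=\|h\|^2V. \tag{15}
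$$

Now take $P=P_x$ and write $M=M(h)$. Then $\|h\|^2=h^\top\Gamma h=\operatorname{tr}(V^{q-1}M^2)$. Hölder's inequality in an eigenbasis of $V$ gives

$$
\operatorname{tr}(V^{q-1}M^2)\le\big(\operatorname{tr}V^qM^2\big)^{1-1/q}\big(\operatorname{tr}M^2\big)^{1/q}\le Q_x(h)^{1-1/q}\big(N\|M\|^2\big)^{1/q}.
$$

Combine this with (15) and $\|V\|\le d^{1/q}$, and rearrange:

$$
\|M\|^2\le(dN)^{1/(q-1)}Q_x(h)\le e\,Q_x(h).
$$

**(c)** Minimizing (14) over $P$ gives $\phi(x)\ge\ln\det G-d\ln N$. At $P=G^{-1}/d$ we have $\operatorname{tr}V=1$, so $\Psi\le1/q+d\ln d+\ln\det G$. The difference of these bounds is at most $dq$.

Let $x$ converge to a boundary point. Since

$$
h^\top Gh=\|M(h)\|_F^2\ge\Big\|\sum_ih_iA_i\Big\|_F^2\Big/\|S(x)\|^2,
$$

the smallest eigenvalue of $G$ stays bounded away from zero. The matrix $M(x_0-x)=S(x)^{-1/2}S(x_0)S(x)^{-1/2}-I$ has norm tending to infinity, so the largest eigenvalue of $G$ tends to infinity. Hence $\phi(x)\to\infty$. ∎

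## Appendix B. Proof of Lemma 2

**(a)** In an eigenbasis of $D$, the weighted AM–GM inequality and the symmetry of $X$ give

$$
\sum_{i,j}X_{ij}^2\lambda_i^{2a}\lambda_j^{2q-2a}\le\sum_{i,j}X_{ij}^2\Big(\tfrac aq\lambda_i^{2q}+\big(1-\tfrac aq\big)\lambda_j^{2q}\Big)=[X]^2 .
$$

**(b)** By cyclicity, assume $b$ is the largest exponent. Then $a,c\le q$, and the trace equals

$$
\operatorname{tr}\big((D^aX_1D^{q-a})(D^{q-c}X_2D^c)X_3\big).
$$

By Cauchy–Schwarz and part (a), its absolute value is at most $[X_1][X_2]\|X_3\|$. ∎

## Appendix C. Proof of Theorem 2

We use the inequality of Lieb and Thirring (1976): for PSD matrices $X,Y$ and $q\ge1$,

$$
\operatorname{tr}(Y^{1/2}XY^{1/2})^q\le\operatorname{tr}(X^qY^q).
$$

*Contraction.* Normalize at the current pair $(x,P)$. First, $\Gamma\succ0$. Indeed, if $h^\top\Gamma h=0$, then the range of $M(h)$ lies in $\ker V$. By (15), $\ker V\subseteq\ker M(h)$. So $M(h)^2=0$ and $h=0$.

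Put $\gamma=\operatorname{tr}\Gamma-d-\ln\det\Gamma$, and note that $\Psi(x,I)=\frac1q\operatorname{tr}\Gamma$. For any $Y\succ0$, the Lieb–Thirring inequality and (5) give

$$
\operatorname{tr}\big(B^\top(Y\otimes I)B\big)^q\le\operatorname{tr}\big[(BB^\top)^q(Y^q\otimes I)\big]=\operatorname{tr}(\Gamma Y^q).
$$

The algorithm moves to $Y=\Gamma^{-1/q}$, and so

$$
\Psi(x,\Gamma^{-1/q})\le\tfrac1q(d+\ln\det\Gamma)=\Psi(x,I)-\gamma/q .
$$

On the other hand, convexity gives, for every $Y\succ0$,

$$
\Psi(x,Y)\ge\Psi(x,I)+\operatorname{tr}(\Gamma(Y-I))-\ln\det Y\ge\Psi(x,I)-\gamma . \tag{16}
$$

Thus the current gap is at most $\gamma$, and the round reduces it by at least $\gamma/q$. By Lemma 1(c), the final gap is at most $\delta^2/8$.

*Accuracy.* Now normalize at $(x,P_x)$, where $\Gamma=I$. Let $P$ be the final iterate, with eigenvalues $\pi_i$. The first inequality in (16) gives

$$
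\sum_i(\pi_i-1-\ln\pi_i)\le\delta^2/8,
$$

so $\|P-I\|\le\delta$.

Let $V_*=B^\top B$ and $v=\|V_*\|$, so that $v^q\le d$. The matrix $V=B^\top(P\otimes I)B$ satisfies $\|V-V_*\|\le\delta v$. Since $\delta\le1/q$, telescoping gives

$$
\|V^j\|\le ev^j,\qquad\|V^j-V_*^j\|\le ej\delta v^j\qquad(j\le q).
$$

We have

$$
Z-Z_x=V^q-V_*^q+B^\top\big[(P-I)\otimes V^{q-1}+I\otimes(V^{q-1}-V_*^{q-1})\big]B .
$$

Therefore $\|Z-Z_x\|\le2eq\delta v^q\le6qd\delta$. For $j=1,2$, Lemma 1(b) then gives

$$
\big|\operatorname{tr}\big((Z-Z_x)M(h)^j\big)\big|\le6qdN\delta\,\big(eQ_x(h)\big)^{j/2}\le\eta\,Q_x(h)^{j/2}.
$$

Together with (6), this proves the theorem. ∎

## Appendix D. Proof of Theorem 3

We use three standard properties of a $\nu$-self-concordant barrier (Nesterov, 2004, Sections 4.1–4.2). Let $x\in\operatorname{int}\Omega$ and $s=\|y-x\|_x$.

- **(S1)** If $s<1$, then $y\in\operatorname{int}\Omega$ and $(1-s)\|h\|_x\le\|h\|_y\le\|h\|_x/(1-s)$ for all $h$.
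- **(S2)** If $y\in\operatorname{int}\Omega$, then $(\nabla\Phi(y)-\nabla\Phi(x))^\top(y-x)\ge s^2/(1+s)$.
- **(S3)** $\|\nabla\Phi(x)\|_x^*\le\sqrt\nu$, and $\nabla\Phi(x)^\top(y-x)\le\nu$ for all $y\in\Omega$.

Theorems 1 and 2 give

$$
H(x)\preceq\nabla^2\Phi(x)\preceq\kappa H(x),\qquad\|g(x)-\nabla\Phi(x)\|_x^*\le\eta\sqrt\Lambda=\frac r{12\kappa}. \tag{17}
$$

**Lemma 3.** Let $u$ be a finite convex function. Let $z(\beta)$ minimize $\beta u+\Phi$, and let $z_c$ minimize $\Phi$.

(a) If $|\beta'/\beta-1|\le\alpha$, then $\|z(\beta')-z(\beta)\|_{z(\beta)}\le r$.

(b) If $\beta(\max_\Omega u-\min_\Omega u)\le r^2/8$, then $\|z(\beta)-z_c\|_{z_c}\le r/2$.

(c) $u(z(\beta))-\min_\Omega u\le\nu/\beta$.

**Proof.** Write $z=z(\beta)$ and $z'=z(\beta')$. Optimality gives $-\nabla\Phi(z)/\beta\in\partial u(z)$, and likewise at $z'$. Monotonicity of $\partial u$ and (S3) yield

$$
(\nabla\Phi(z')-\nabla\Phi(z))^\top(z'-z)\le(\beta'/\beta-1)\nabla\Phi(z)^\top(z'-z)\le\tfrac r2\|z'-z\|_z .
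$$

Part (a) follows from (S2).

For (b), the subgradient inequality gives $\nabla\Phi(z)^\top(z-z_c)\le\beta(u(z_c)-u(z))\le r^2/8$. Apply (S2), using $\nabla\Phi(z_c)=0$.

Part (c) follows from the subgradient inequality and (S3). ∎

**Lemma 4.** Let $z$ minimize $u+\Phi$, and suppose $\|x-z\|_x\le3r$. Then all iterates of Center$(u,x)$ lie in $\operatorname{int}\Omega$. Its output $x^+$ satisfies $\|x^+-z\|_z\le r$ and $u(x^+)-u(z)\le\nu$.

**Proof.** Let $H=H(x)$ and $\mathcal D=\{y:\|y-z\|_H\le3r\}$. By (17), $x\in\mathcal D$, and every $y\in\mathcal D$ satisfies $\|y-x\|_x\le6r\sqrt\kappa=1/4$. By (S1), $\mathcal D\subseteq\operatorname{int}\Omega$ and

$$
\tfrac12H\preceq\nabla^2\Phi(y)\preceq2\kappa H\qquad(y\in\mathcal D).
$$

So on $\mathcal D$ the map $y\mapsto y-H^{-1}\nabla\Phi(y)/(2\kappa)$ contracts the $H$-norm by the factor $1-1/(4\kappa)$.

An iteration applies this map, with $g$ in place of $\nabla\Phi$, followed by a proximal map that is nonexpansive in the $H$-norm. With exact gradients, $z$ is a fixed point. By (17), the gradient error has $H^{-1}$-norm at most $\xi:=r/(8\sqrt\kappa)$. The iterates $x^j$ therefore satisfy

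$$
\|x^{j+1}-z\|_H\le\Big(1-\frac1{4\kappa}\Big)\|x^j-z\|_H+\frac\xi{2\kappa}.
$$

They stay in $\mathcal D$, and after $J$ steps

$$
\|x^+-z\|_H\le3re^{-J/(4\kappa)}+2\xi\le\frac r{2\sqrt\kappa}.
$$

Hence $\|x^+-z\|_z\le r$.

Optimality of the last step gives

$$
w:=-g(x^{J-1})-2\kappa H(x^+-x^{J-1})\in\partial u(x^+).
$$

By (S3), $\|w\|_{H^{-1}}\le\sqrt{2\kappa\nu}+\xi+12\kappa r$. Therefore $u(x^+)-u(z)\le3r\|w\|_{H^{-1}}\le\nu$. ∎

**Proof of Theorem 3.** We check the hypothesis of Lemma 4 at every call to Center.

*The first call.* The minimizer $z$ of $f_0+\Phi$ satisfies $\nabla\Phi(z)=g(x_0)$. By (17) and (S2), $\|x_0-z\|_{x_0}\le3r$.

*Consecutive calls within a loop.* Lemma 4 gives $\|x-z(\beta)\|_{z(\beta)}\le r$. By Lemma 3(a) and (S1), the next parameter $\beta'$ satisfies

$$
\|x-z(\beta')\|_x\le2r/(1-r)\le3r .
$$

*The change of loops.* If $\|h\|\le r_0$, then $x_0\pm h\in\Omega$. So at $x_0$ we have $\|M(h)\|\le1$ and $Q_{x_0}(h)\le2d$. Theorem 2 and (6) give $|\hat g^\top h|\le4d$. Hence $\|g(x_0)\|\le2\nu/r_0$, and $f_0$ varies by at most $4\nu R_0/r_0$ on $\Omega$.

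Lemma 3(b) now applies both to the last minimizer of the first loop and to the first minimizer $z$ of the second. Using (S1), the current point satisfies

$$
\|x-z_c\|_{z_c}\le1.6r,\qquad\|x-z\|_{z_c}\le2.1r .
$$

One more application of (S1) gives $\|x-z\|_x\le3r$.

*Accuracy and iteration count.* Lemma 4 applies throughout, so all iterates are strictly feasible. At termination, Lemmas 3(c) and 4 give

$$
f(x)-\min_\Omega f\le2\nu/\beta\le\epsilon .
$$

Since $\nu/r^2$ is polynomial in $N$, the two loops make $O\big(\alpha^{-1}\log\frac{NR_0\epsilon_0}{r_0\epsilon}\big)$ calls. Finally, $\alpha^{-1}=O(\sqrt d\,q^{3/2})$, $J=O(q\log q)$ and $\log(1/\eta)=O(\log N)$, which gives the stated bounds. ∎
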